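\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{times,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{obs}[theorem]{Observation}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\rev}{\operatorname{rev}}
\newcommand{\area}{\operatorname{Area}}
\newcommand{\cost}{\operatorname{cost}}

\title{Measuring Similarity Between Space Curves via Homotopy Area:\\ The Complexity of Plateau's Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The least area swept by a deformation of one curve into another is a natural measure of their similarity. It can be computed in polynomial time in the plane, and for simple curves on surfaces. For curves in space it is the value of the classical Plateau problem, which asks for the least area of a disk with a given boundary. This paper determines how well that value can be computed. For arbitrary polygonal curves in any fixed dimension, we find a homotopy whose area is within a factor $1+\eps$ of the global minimum, in time $2^{O(\log^3(1/\eps))}$ times a fixed polynomial in the input size. We also show that the exact problem is NP-hard, even for a simple polygon in $\R^3$, and that the dependence on $1/\eps$ cannot be made polynomial unless $\mathrm{FPT}=\mathrm{W[1]}$.
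\end{abstract}

\section{Introduction}

Many tasks in graphics, medical imaging and trajectory analysis need a number that says how alike two curves are. Chambers and Wang~\cite{CW} proposed the \emph{homotopy area}, the least area that must be swept to deform one curve into the other, and computed it for simple curves in the plane and on orientable surfaces. They noted that for curves in space this quantity is the subject of Plateau's problem, and they confined their algorithms to two-dimensional domains.

In this paper we treat curves in $\R^d$, for any fixed $d\ge3$. Two paths with common endpoints form a closed curve, and a homotopy between them is a disk spanning that curve. Douglas~\cite{Douglas} and Rad\'o~\cite{Rado} proved around 1930 that a disk of least area exists. We ask how long it takes to find one.

\paragraph{Related work.}
In the plane, the problem is well understood. Nie~\cite{Nie} gave a polynomial-time algorithm for curves that cross themselves. Fasy, Karako\c{c} and Wenk~\cite{FKW} and Chang et al.~\cite{CFMMW} described the optimal homotopies, and Buchbinder et al.~\cite{BKKV} studied their existence through Douglas's theorem. The algorithms work with the cells into which the curve cuts the plane. A space curve has no such cells.

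For Plateau's problem itself there is a long line of numerical work, including~\cite{Tsuchiya,PP,DH}. These methods look for local minima or stationary points of a discrete energy, and in several cases the discrete solutions are known to converge as the mesh is refined. The problem is not convex, however, and these results do not bound the time needed to get close to the \emph{global} minimum. The best triangulation of a space polygon that uses no new vertices can be found by dynamic programming~\cite{Klincsek,BS}, but it is not a least-area disk even for a skew quadrilateral.

The picture changes if the spanning surface may have any genus. Discrete versions of that problem in $\R^3$ reduce to network flow or linear programming, as shown by Sullivan~\cite{Sullivan} and by Dunfield and Hirani~\cite{DunH}; see also~\cite{CVJ}. This relaxation does not approximate homotopy area within any factor. For example, a commutator of two loops can have positive homotopy area although it is zero as a chain.

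As for lower bounds, Agol, Hass and Thurston~\cite{AHT} proved that least spanning area is NP-hard in a $3$-manifold that is part of the input; their reduction encodes a formula in the manifold. Barequet, Dickerson and Eppstein~\cite{BDE} proved that it is NP-complete to decide whether a space polygon has an embedded triangulation without new vertices. To our knowledge, neither an approximation scheme nor a hardness result was known for least-area disks in Euclidean space.

\paragraph{New work.}
Let the input be two polygonal paths with common endpoints, with $n$ vertices in total and rational coordinates of at most $b$ bits. They may be knotted and may meet themselves and each other. We compute a piecewise linear homotopy with at most $1+\eps$ times the minimum area in time
\[
2^{O(\log^3(1/\eps))}\,(nb)^{O(1)}
\]
(Theorem~\ref{thm:alg}). This is polynomial for fixed $\eps$, and quasi-polynomial even for $\eps=n^{-O(1)}$. We then prove that the exact problem is NP-hard in $\R^3$, and that it has no approximation scheme polynomial in $n$, $b$ and $1/\eps$ unless $\mathrm{FPT}=\mathrm{W[1]}$ (Theorem~\ref{thm:hard}).

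The algorithm rests on a structural fact. A least-area disk can be cut by a nested family of crosscuts, three around each piece, so that the \emph{squares} of their lengths sum to a constant times the area. We may therefore move each crosscut by an $\eps$ fraction of its own length. Since the disk is harmonic, $O(\log^3(1/\eps))$ bits describe the shape of a crosscut to this accuracy, and dynamic programming finds the best family. The proof combines the classical length--area method~\cite{Courant} with a randomly shifted dissection in the style of Arora~\cite{Arora}. We dissect the conformal parameter domain of the unknown disk, not the ambient space. A different tree of crosscuts, for planar domains, appears in work of Bishop~\cite{Bishop}.

For the lower bound we use a nearly flat curve that passes many times over parts of one side of a square. Being a disk, the surface must attach its main sheet to one of the passes at each such place. These choices interact through the Dirichlet energy of the sheet, and we show that the interactions can be prescribed at will.

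\section{Definitions and Background}

Constants in $O(\cdot)$ depend only on $d$. We assume that $1/\eps$ is a sufficiently large integer.

\paragraph{Curves and disks.}
We write $|\gamma|$ for the length of a curve, $\rev(\gamma)$ for its reversal, and $\circ$ for concatenation. A \emph{polygon} is a closed polygonal curve, not necessarily simple. A \emph{disk spanning} a closed curve $\Gamma$ is a Lipschitz map $u$ from the closed unit disk to $\R^d$ whose restriction to the circle is a monotone parameterization of $\Gamma$. It need not be injective. Its area is $\int|u_x\wedge u_y|$, and $A(\Gamma)$ denotes the infimum of these areas.

Up to reparameterization, the Lipschitz homotopies between two paths $P$ and $Q$ with common endpoints are the disks spanning $P\circ\rev(Q)$. So the \emph{homotopy area} is $\sigma(P,Q)=A(P\circ\rev(Q))$, and from now on we work with a single polygon $\Gamma$.

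We use three elementary bounds. Coning gives $A(\Gamma)\le|\Gamma|^2$. Gluing disks shows that $\sigma$ obeys the triangle inequality. If $\Gamma'$ arises by moving each vertex of $\Gamma$ a distance at most $\rho$, then $|A(\Gamma)-A(\Gamma')|\le\rho(|\Gamma|+|\Gamma'|)$.

Diagonals of a polygon are \emph{non-crossing} if their endpoints do not interleave in the cyclic order. A \emph{triangulation} is the spanning disk formed by the flat triangles of a maximal non-crossing set of diagonals. One of least area is found in cubic time~\cite{Klincsek,BS}. The next observation is proved in Appendix~\ref{app:gap}.

\begin{obs}\label{obs:gap}
For a polygon with $n$ vertices and $b$-bit coordinates, either we can find a triangulation of area zero in polynomial time, or $A(\Gamma)\ge2^{-O(b+\log n)}$.
\end{obs}

\paragraph{Slicing.}
For a polygon, the infimum $A(\Gamma)$ is unchanged if we allow only piecewise linear disks. Let $u$ be such a disk and $\tau$ a linear function on $\R^d$ of norm at most $1$. For all but finitely many $t$, which we call \emph{regular}, the \emph{slice} $\{\tau\circ u=t\}$ is a disjoint union of arcs and circles. The arcs match the points of $\Gamma$ at level $t$ without crossings. The length of a slice means the length of its image. By the coarea formula, the integral of this length over $t$ is at most $\area(u)$.

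\paragraph{Plateau's problem.}
We need the classical existence theorem in the following form.

\begin{theorem}[Douglas~\cite{Douglas}, Rad\'o~\cite{Rado}; see~\cite{Courant}]\label{thm:DR}
Let $\Gamma$ be a simple polygon in $\R^d$. There is a continuous map $u$ of the closed unit disk that sends the circle homeomorphically onto $\Gamma$, is harmonic in the interior, and satisfies $|u_x|=|u_y|$, $u_x\cdot u_y=0$ and $\area(u)=\frac12\int|\nabla u|^2\le A(\Gamma)$.
\end{theorem}

\section{Structure of Optimal Homotopies}\label{sec:structure}

In this section $\Gamma$ is a simple polygon with $n$ edges, and $u$ is given by Theorem~\ref{thm:DR}. We first show that little of the area lies close to $\Gamma$.

\begin{lemma}\label{lem:collar}
The part of $u$ within distance $\beta$ of any given line has area at most $3\beta|\Gamma|$.
\end{lemma}

\begin{proof}
Let $\ell$ be the line and $\phi(p)=(\beta^2+\operatorname{dist}(p,\ell)^2)^{1/2}$. This function is smooth, convex and $1$-Lipschitz. Since $u$ is harmonic,
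\[
\Delta(\phi\circ u)=D^2\phi(u_x,u_x)+D^2\phi(u_y,u_y)\ge0 .
\]
Within distance $\beta$ of $\ell$ we have $D^2\phi(v,v)\ge|v^\perp|^2/(3\beta)$, where $v^\perp$ is the component of $v$ normal to $\ell$. Conformality gives $|u_x^\perp|^2+|u_y^\perp|^2\ge|u_x|^2$, and $|u_x|^2$ is the area element. It therefore suffices to show that $\int\Delta(\phi\circ u)\le|\Gamma|$.

By Green's formula and conformality, the integral over a concentric disk of radius less than $1$ is at most the length of the image of its boundary. By Poisson's formula, that image is an average of rotated parameterizations of $\Gamma$, so its length is at most $|\Gamma|$.
\end{proof}

Now move $u$ to the upper half-plane by a conformal map. The measure $d\nu=|\nabla u|^2\,dx\,dy$ has total mass at most $2A(\Gamma)$. Consider an interval $I=[x_0,x_1]$ of length $h$. Its \emph{arch} is the path that climbs from $(x_0,0)$ to $(x_0,h)$, crosses to $(x_1,h)$ and descends to $(x_1,0)$. Let $\gamma_I$ be the image of the arch under $u$. The region between the arch of $I$ and the arches of its two halves is the rectangle $W_I=I\times[h/2,h]$.

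To measure the size of $u$ near an arch, let $B(x,y)=[x-2y,x+2y]\times[y/4,2y]$, and define
\[
m(x,h)^2=\sum_{j\ge0}2^{j/2}\,\nu\big(B(x,2^{-j}h)\big),\qquad m_I=m(x_0,h)+m(x_1,h).
\]
For $y=2^{-j}h$ we have $\nu(B(x,y))^{1/2}\le2^{-j/4}m(x,h)$. The interior estimates for harmonic functions then give, for every multi-index $\alpha\ne0$,
\begin{equation}\label{eq:cauchy}
|\partial^\alpha u|\le (C/y)^{|\alpha|}\,\alpha!\;2^{-j/4}\,m(x,h)\quad\text{on }[x-y,x+y]\times[y/2,y],
\end{equation}
where $C$ is a constant. In particular $|\gamma_I|=O(m_I)$, and the part of the arch below height $2^{-r}h$ has an image of length $O(2^{-r/4}m_I)$.

The \emph{dyadic intervals} of an interval $I_0$ are $I_0$, its halves, their halves, and so on.

\begin{lemma}\label{lem:dyadic}
For all $\beta,H_1>0$ there is an interval $I_0\supseteq[-H_1,H_1]$ whose dyadic intervals satisfy
\[
\text{(i)}\ \sum_I m_I^2=O(A(\Gamma)),\qquad
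\text{(ii)}\ \sum_{I:\,|\gamma_I|\le\beta}|\gamma_I|^2=O(n\beta|\Gamma|),\qquad
\text{(iii)}\ |\gamma_{I_0}|\le\beta .
\]
\end{lemma}

\begin{proof}
Fix a large $H_0\ge2H_1$. Choose $H\in[H_0,2H_0]$ with $\log H$ uniform, choose $s$ uniformly in $[-H/2,H/2]$, and let $I_0=[s-H,s+H]$. Condition on $H$, and consider the endpoints of the dyadic intervals of one length $h\le2H$. For any function $F\ge0$, the expected sum of $F$ over these points is at most
\begin{equation}\label{eq:shift}
\frac{H/h+1}{H}\int F\;\le\;\frac3h\int F .
\end{equation}

We have $\int\nu(B(x,y))\,dx=4y\,\nu(\R\times[y/4,2y])$. So the intervals of length $h$ contribute
\[
O\Big(\sum_{j\ge0}2^{-j/2}\,\nu\big(\R\times[2^{-j-2}h,\,2^{-j+1}h]\big)\Big)
\]
to the expectation of the sum in (i). For fixed $j$, a point lies in at most four of these strips as $h$ varies. Hence that expectation is $O(A(\Gamma))$.

For a measurable set $Z$ in the half-plane, let $|\gamma_I|_Z$ be the length of the image of the part of the arch inside $Z$. We claim that
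\begin{equation}\label{eq:local}
\mathbb{E}\sum_I|\gamma_I|_Z^2=O(\nu(Z)).
\end{equation}
Write $G=\mathbf 1_Z|\nabla u|^2$. By Cauchy--Schwarz, the squared length coming from a vertical side at $x$ is at most $2\sqrt h\int_0^h\sqrt y\,G(x,y)\,dy$. By~\eqref{eq:shift}, the vertical sides of height $h$ contribute $O\big(\int_{Z\cap\{y<h\}}\sqrt{y/h}\,d\nu\big)$ in expectation, and the sum over $h$ is geometric. The squared lengths coming from the horizontal sides at height $h$ sum to at most $h\int G(x,h)\,dx$. Since $\log H$ is uniform, the expected sum of these terms over $h$ is at most $\nu(Z)/\ln2$. This proves~\eqref{eq:local}.

For (ii), let $Z$ be the preimage of the $\beta$-neighborhood of $\Gamma$. It contains every arch with $|\gamma_I|\le\beta$, and $\nu(Z)\le6n\beta|\Gamma|$ by Lemma~\ref{lem:collar}. For (iii), let $Z$ be the set of points at distance at least $H_0/2$ from the origin. It contains the arch of $I_0$, and $\nu(Z)\to0$ as $H_0\to\infty$. By Markov's inequality, with positive probability none of the three sums exceeds four times its expectation.
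\end{proof}

\section{Minimum Area Homotopies in Space}

We turn Lemma~\ref{lem:dyadic} into a dynamic program. Until Section~\ref{sec:time} we assume that $A(\Gamma)\le1$, and we aim for an additive error of $O(\eps)$.

\subsection{Relations to Polygonal Templates}

Let $r=\lceil4\log_2(1/\eps)\rceil$. The following is a standard count of analytic functions; compare~\cite{KT}.

\begin{obs}\label{obs:net}
Fix a constant $C\ge1$ and $q\in\{1,2\}$. In time $2^{O(r^{q+1})}$ we can list rational arrays, indexed by the grid of spacing $\eps$ in $[0,1]^q$, with the following property. Every $f:[0,1]^q\to\R^d$ with $|\partial^\alpha f|\le C^{|\alpha|+1}\alpha!$ for all $\alpha$ agrees with some listed array to within $\eps^3$ at all grid points.
\end{obs}

\begin{proof}
Split the cube into $O(1)$ cubes of side at most $1/(4C)$. On each of them, $f$ is within $\eps^3/2$ of a Taylor polynomial of degree $O(r)$. After rescaling the small cube to unit size, the $O(r^q)$ coefficients are bounded, and we may round them to $O(r)$ bits. List the grid values for all choices of rounded coefficients.
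\end{proof}

An \emph{arch template} is the polygonal path through the entries of $2r+1$ listed one-dimensional arrays, in order. A \emph{patch template} is the triangulated square whose vertices are the entries of a listed two-dimensional array. There are $2^{O(r^3)}$ templates of each kind. Scaled copies of them will stand in for the curves $\gamma_I$ and the surfaces $u(W_I)$. The next observation closes the narrow gaps between neighboring copies.

\begin{obs}\label{obs:zip}
Let $\gamma$ be the image, under a continuous map, of the walk around a plane tree with $O(1)$ edges. Suppose that points cut $\gamma$ into pieces of length at most $\rho$, and that the vertices of a polygon $\Omega$ lie, in order, within distance $\rho$ of these points. Then $\Omega$ has a triangulation of area $O(\rho|\Omega|+\rho^2)$.
\end{obs}

\begin{proof}
Assign to each moment of the walk the vertex belonging to the last cut point passed. Two moments at the same point of the tree receive vertices at distance at most $4\rho$. Join such pairs along each tree edge. These diagonals do not cross. Along a tree edge they bound triangles of diameter $O(\rho)$ that each have their own edge of $\Omega$ as a side; if both vertices advance at once, advance them one after the other. What remains are $O(1)$ polygons at the nodes of the tree, each with $O(1)$ sides and diameter $O(\rho)$.
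\end{proof}

\subsection{The Algorithm}\label{sec:dp}

The dynamic program takes a polygon $p_0,\dots,p_{M-1}$ and a parameter $\delta\in(0,1)$, both chosen in Section~\ref{sec:long}. A \emph{scale} is a power of two between $\delta$ and a sufficiently large constant. For $i\le j$, a \emph{chord from $i$ to $j$} is one of the following:
\begin{itemize}
\item the segment $p_ip_j$, which we call \emph{straight}, and \emph{trivial} if $i=j$;
\item the path that starts at $p_i$, follows $p_i+m\,a$ for a scale $m$ and an arch template $a$, and ends at $p_j$.
\end{itemize}

A \emph{step} derives a chord $c$ from $i$ to $l$ out of a chord $c'$ from $i$ to $j$ and a chord $c''$ from $j$ to $l$. Let $\Omega=c'\circ c''\circ\rev(c)$. We define $\cost(c,c',c'')$ as the least area of a disk spanning $\Omega$ that has one of two forms:
\begin{itemize}
\item a triangulation of $\Omega$;
\item a patch $S=p_i+m\,S_0$, for a scale $m$ and a patch template $S_0$, together with a triangulation of the gap between $\Omega$ and $S$. The gap is the polygon that runs around $\Omega$ from some vertex, crosses to some vertex of $\partial S$, runs backwards around $\partial S$, and crosses back.
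\end{itemize}
We charge an extra fee $\xi=\eps\delta^2/M$ per step, to keep the output small. The recurrence is
\[
T(c)=\begin{cases}0,&\text{if $c$ is straight and goes from $i$ to $i$ or $i+1$;}\\[2pt]
\min_{c',c''}\{\,T(c')+T(c'')+\cost(c,c',c'')+\xi\,\},&\text{otherwise.}\end{cases}
\]
Here $T(c)$ means the least total over all finite derivations of $c$. Gluing the disks in a derivation of the straight chord from $0$ to $M-1$ gives a disk spanning the whole polygon. It remains to show that a cheap derivation exists.

Call a polygon \emph{fine} if all its edges have length at most $\delta$. It has \emph{$n'$ corners} if it is a subdivision of a polygon with $n'\ge3$ vertices. Both ends of an edge of length zero count as corners.

\begin{lemma}\label{lem:fine}
Let $i_1<\dots<i_{M'}$, and suppose that $\Gamma'=(p_{i_1},\dots,p_{i_{M'}})$ is a fine polygon with $n'$ corners and $A(\Gamma')\le2$. Then the straight chord from $i_1$ to $i_{M'}$ can be derived from trivial chords and the other edges of $\Gamma'$, each edge used once, in $O(M'+\delta^{-2})$ steps of total cost at most
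\[
(1+O(\eps))\,A(\Gamma')+O(n'M'\delta^2/\eps^2).
\]
\end{lemma}

\begin{proof}
Since $d\ge3$, an arbitrarily small perturbation of the corners makes $\Gamma'$ simple. Take one that moves vertices by at most $\delta/4$ and changes $A$ by at most $\delta^2$. Let $u$ span the perturbed polygon as in Section~\ref{sec:structure}, with $\infty$ sent to the first vertex and the real line following the orientation. For real $x$, let $\iota(x)$ be the index at which the edge containing $u(x)$ begins. Then $\iota$ is nondecreasing and $|u(x)-p_{\iota(x)}|\le2\delta$.

Apply Lemma~\ref{lem:dyadic} with $\beta=\delta/\eps$, taking $H_1$ so large that $\iota$ equals $i_1$ and $i_{M'}$ at the ends of $I_0$. Call a dyadic interval \emph{short} if $|\gamma_I|\le\beta$ and \emph{long} otherwise. The interval $I_0$ is short. A long interval has $\delta=O(\eps m_I)$, so by (i) there are $O(\delta^{-2})$ of them.

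\emph{The chords.} To $I=[x_0,x_1]$, of length $h$, we assign a chord $c_I$ from $\iota(x_0)$ to $\iota(x_1)$. If $I$ is short, $c_I$ is straight. If $I$ is long, cut the vertical sides of its arch at heights $h/2,\dots,h/2^r$ and drop the two lowest pieces. This leaves $2r+1$ segments. Let $m\in[m_I,2m_I)$ be a scale. By~\eqref{eq:cauchy}, Observation~\ref{obs:net} applies to $(u-p_{\iota(x_0)})/m$ on each segment, parameterized by $[0,1]$. The resulting template defines $c_I$. Its vertices lie within $O(\eps m_I)$ of points that cut $\gamma_I$ into pieces of length $O(\eps m_I)$. Also $|c_I|=O(m_I)$, because its $O(r/\eps)$ inner vertices are each displaced by only $O(\eps^3m_I)$.

\emph{The derivation.} At some finite depth, all dyadic intervals are short and have their ends on equal or consecutive edges. Their chords are trivial or are edges of $\Gamma'$, and each edge other than the closing one occurs once. Above this depth we derive $c_I$ from $c_{I'}$ and $c_{I''}$, where $I'$ and $I''$ are the halves of $I$.

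\emph{Case (1): $I$, $I'$ and $I''$ are all short.} If two of the three indices coincide, one child is trivial and the other equals $c_I$. We then skip the step and discard the derivation of the trivial child. Otherwise the step is a triangle of area $O(\beta^2)$. Different triangles of this kind have different middle indices. So there are at most $M'$ of them, with total cost $O(M'\delta^2/\eps^2)$.

\emph{Case (2): one of them is long.} Let $m=m_I+m_{I'}+m_{I''}$, so that $\delta=O(\eps m)$. Let $s$ be the sum of $|\gamma_J|$ over the short intervals $J$ among the three, and put $\rho=\eps m+s=O(m)$.

Identify $W_I$ affinely with the unit square. By~\eqref{eq:cauchy} and Observation~\ref{obs:net}, some patch $S$ agrees with $u$ to within $O(\eps^3m)$ at the grid points. The first and second derivatives of $u$ on the square are $O(m)$. So the derivative of $S$ is within $O(\eps m)$ of that of $u$, and
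\[
\area(S)\le\area(u|_{W_I})+O(\eps m^2).
\]
Now follow the arches of $I'$ and $I''$ and the reversed arch of $I$, as a closed walk based at the upper left corner of $W_I$. Then follow $\partial W_I$ backwards. This is the walk around a tree, namely $\partial W_I$ cut open at that corner with three vertical legs attached. The gap polygon, with its crossing placed at that corner, has length $O(m)$. It follows the image of this walk as in Observation~\ref{obs:zip}, with parameter $O(\rho)$. Hence the step costs at most
\[
\area(u|_{W_I})+O(\rho m)\le\area(u|_{W_I})+O(\eps m^2+s^2/\eps).
\]

The rectangles $W_I$ do not overlap, and each interval takes part in at most two steps. By (i) and (ii), the sum of the $m^2$ is $O(A(\Gamma')+\delta^2)$ and the sum of the $s^2$ is $O(n'M'\delta^2/\eps)$. Adding up the costs proves the lemma.
\end{proof}

\subsection{The Case of Long Edges}\label{sec:long}

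If $|\Gamma|$ is polynomially bounded, we can subdivide $\Gamma$ finely and apply Lemma~\ref{lem:fine} once. But a polygon with $A(\Gamma)\le1$ may have exponentially long edges. The next lemma, proved in Appendix~\ref{app:long}, handles them. The idea is that, away from polynomially many places, a good disk consists of thin strips between nearly parallel edges. Two triangles suffice for each strip.

\begin{lemma}\label{lem:long}
In time polynomial in $n$, $b$ and $1/\eps$ we can compute a number $\delta$, with $1/\delta$ polynomially bounded, and a polygon $\Gamma^+$ obtained from $\Gamma$ by subdividing edges and inserting out-and-back excursions along segments, such that the following holds. If $A(\Gamma)\le1$, then non-crossing diagonals cut $\Gamma^+$ into triangles and fine polygons $\Gamma_i$, with $M_i$ vertices and $n_i$ corners, where
\[
(\text{area of the triangles})+\sum_iA(\Gamma_i)\le A(\Gamma)+O(\eps)
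\qquad\text{and}\qquad\sum_in_iM_i\delta^2=O(\eps^3).
\]
\end{lemma}

\subsection{Time Complexity Analysis}\label{sec:time}

We run the dynamic program on $\Gamma^+$. Suppose that $A(\Gamma)\le1$, and consider the pieces given by Lemma~\ref{lem:long}. In each piece, derive the edge joining its first and last vertex from its other edges. This takes one step for a triangle, and Lemma~\ref{lem:fine} does it for a fine polygon. Together these steps derive the straight chord from $0$ to $M-1$. There are $O(M/\delta^2)$ of them, so the fees sum to $O(\eps)$, and the value computed is at most $A(\Gamma)+O(\eps)$. Triangles of area zero turn a disk spanning $\Gamma^+$ into one spanning $\Gamma$.

There are $2^{O(r^3)}M^2\log(1/\delta)$ chords. For each triple of chords we evaluate $\cost$ from above, to within $\xi$, by trying every patch and every crossing. This needs only polynomially many bits of each square root, and it adds $O(\eps)$ to the value. The recurrence is cyclic, but its costs are positive, so Knuth's extension of Dijkstra's algorithm~\cite{Knuth} solves it in time polynomial in the number of chords. A derivation of value at most $2$ has at most $2/\xi$ steps, so we can also write down its disk.

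Finally we remove the assumption $A(\Gamma)\le1$. By Observation~\ref{obs:gap} we may assume that $2^{-O(b+\log n)}\le A(\Gamma)\le|\Gamma|^2$. So one of $O(b+\log n)$ rescalings by a power of two puts $A(\Gamma)$ in $[1/4,1]$. We try them all, ignore runs whose value exceeds $2$, and return the disk that is smallest at the original scale. Dividing $\eps$ by a constant gives our first main result.

\begin{theorem}\label{thm:alg}
Fix $d\ge3$. Given $\eps\in(0,1/2)$ and a polygon $\Gamma$ in $\R^d$ with $n$ vertices and $b$-bit rational coordinates, we can compute a piecewise linear disk spanning $\Gamma$ with area at most $(1+\eps)A(\Gamma)$, deterministically, in time $2^{O(\log^3(1/\eps))}(nb)^{O(1)}$. In particular, for polygonal paths $P$ and $Q$ with common endpoints, we can compute a homotopy of area at most $(1+\eps)\sigma(P,Q)$ in this time.
\end{theorem}

\section{Hardness of Minimum Area Homotopies in Three Dimensions}

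We reduce from \textsc{Clique}, which is NP-hard, and W[1]-hard in the clique size $k$~\cite{DF}. Let $N$ be the number of ordered pairs of adjacent vertices in the given graph. We may assume that the vertices are integers in $[1,N]$ and that $3\le k\le N$. Call a quantity \emph{moderate} if it is at most $N^{O(1)}2^{k^{O(1)}}$. The last parameter we choose is a height $\lambda$. We write $O^*(x)$ for $x$ times a moderate factor that does not depend on $\lambda$.

We use the usual edge-selection encoding~\cite{FHRV}. There is one \emph{gadget} for each pair of colors from $\{1,\dots,k\}$, with one \emph{slot} for each of its two colors. This makes $L=k(k-1)$ slots. A \emph{selection} picks for each gadget $g$ an option $a_g\in\{1,\dots,N\}$, that is, an ordered pair of adjacent vertices. These two vertices become the values $c_l$ of its slots. Let
\[
\Phi=\sum_{l<l'\text{ of the same color}}(c_l-c_{l'})^2 .
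\]
The minimum $\Phi_{\min}$ over all selections is $0$ if the graph has a $k$-clique, and at least $1$ otherwise.

\paragraph{Step 1: Prescribing interactions.}
Let $f$ be a piecewise linear function supported in $[1/4,3/4]$. Let $\tilde f$ be the harmonic function on the unit square that equals $f$ on the side $y=0$ and vanishes on the other sides. Put $E(f,h)=\int\nabla\tilde f\cdot\nabla\tilde h$ and $E(f)=E(f,f)$. With $\hat f_j=\int f(x)\sin(\pi jx)\,dx$, we have
\begin{equation}\label{eq:series}
\tilde f=\sum_{j\ge1}2\hat f_j\sin(\pi jx)\frac{\sinh(\pi j(1-y))}{\sinh(\pi j)},\qquad
E(f,h)=\sum_{j\ge1}2\pi j\coth(\pi j)\,\hat f_j\hat h_j .
\end{equation}
Integrate $\hat f_j$ and $\hat h_j$ by parts and use $\sum_j\cos(jt)/j=-\ln|2\sin(t/2)|$. This writes $E(f,h)$ as the integral of $f'(x)h'(y)$ against $-\frac1\pi\ln|x-y|$ plus a kernel that is smooth on $[1/4,3/4]^2$. Integrating the smooth part back gives
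\begin{equation}\label{eq:kernel}
E(f,h)=-\frac1\pi\iint f'(x)h'(y)\ln|x-y|\,dx\,dy+O(\|f\|_1\|h\|_1).
\end{equation}
The main term is unchanged if the $x$-axis is rescaled. For disjoint supports it equals $-\frac1\pi\iint f(x)h(y)/(x-y)^2$.

Accordingly, for weights $\mu,\mu'$ on disjoint finite sets of integers, let
\[
\langle\mu,\mu'\rangle=-\sum_{x,y}\frac{\mu(x)\mu'(y)}{(x-y)^2}.
\]
Up to a common factor, we can give these interactions the values we want. The proof is in Appendix~\ref{app:coupling}.

\begin{lemma}\label{lem:coupling}
Let $X_1,\dots,X_L$ be disjoint sets of $q=4L^2$ integers each, of magnitude $O(L^3)$, and let $J_{ll'}\in\{0,-1\}$ for $l'<l$. There is a rational $\theta\ge2^{-L^{O(1)}}$, depending only on $L$, with the following property. For any $\zeta\in(0,1)$, in time polynomial in $L$ and $\log(1/\zeta)$ we can compute $\theta$ and rational weights $\mu_l$ on $X_l$ such that $\frac12\le\|\mu_l\|_1\le2$ and $|\langle\mu_l,\mu_{l'}\rangle-\theta J_{ll'}|\le\zeta$ for all $l'<l$.
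\end{lemma}

\paragraph{Step 2: The polygon.}
Number the gadgets from $0$. Gadget $g$ occupies the interval $[s,s+2q+3]$ with $s=g(2q+4)$. Its two slots receive the sets $\{s+2,\dots,s+q+1\}$ and $\{s+q+2,\dots,s+2q+1\}$. Apply Lemma~\ref{lem:coupling}, with $J_{ll'}=-1$ exactly when the two slots have the same color. For a small $\omega\le1/(10N)$, let $\chi_l$ be the sum of tent functions of half-width $\omega$, centered at the points $x\in X_l$, with integrals $\mu_l(x)$.

A \emph{guard} is a pair of adjacent congruent tents of opposite signs, of total width $2\omega$. Its integral is zero. Let $U=4N+2$ and $\Lambda=U(N+1)$. Suppose that option $a$ of gadget $g$ gives the values $c,c'$ to the slots $l,l'$. We define $\varphi_{g,a}$ as the sum of
\begin{itemize}
\item a left guard centered at $s+1-a/(N+1)$, with $L^1$ norm $Ua$;
\item the function $c\,\chi_l+c'\chi_{l'}$, whose $L^1$ norm is at most $4N$;
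\item a right guard centered at $s+2q+3-a/(N+1)$, sized so that $\|\varphi_{g,a}\|_1=\Lambda$.
\end{itemize}
Both guards move to the \emph{left} as $a$ grows. Now carry all these intervals and functions into $[1/2,3/4]$ by the map $x\mapsto\frac12+\rho x$, keeping heights unchanged. This multiplies $L^1$ norms by $\rho$.

For a selection, let $f=\sum_g\varphi_{g,a_g}$. Consider the term of $E(f)$ that pairs two different gadgets. By~\eqref{eq:kernel}, replacing each tent of $\chi_l$ and each guard by a point weight equal to its integral computes this term with error $O((\omega+\rho^2)\Lambda^2)$. Each slot shares its color with $k-2$ others, so
\[
E(f)=\sum_gE(\varphi_{g,a_g})+\frac\theta\pi\Big(\Phi-(k-2)\sum_lc_l^2\Big)+O\big(L^2\Lambda^2(\zeta+\omega+\rho^2)\big).
\]
Let $t_{g,a}$ be a rational approximation to $\frac12E(\varphi_{g,a})-\frac\theta{2\pi}(k-2)(c^2+c'^2)$ with error $O(\rho^2\Lambda^2)$. We can compute it from~\eqref{eq:kernel}, whose main term is elementary for piecewise linear functions. Choose $\zeta$, $\omega$ and $\rho$, with moderate reciprocals, so that all these errors total at most $\theta/100$.

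Finally, change the height of each right guard so that
\begin{equation}\label{eq:norm}
\|\varphi_{g,a}\|_1=\rho\Lambda+\lambda t_{g,a}.
\end{equation}
This changes $E(f)$ by $O^*(\lambda)$. So if $\lambda$ is small enough, every selection satisfies
\begin{equation}\label{eq:energy}
\Big|\frac12E(f)-\sum_gt_{g,a_g}-\frac{\theta\,\Phi}{2\pi}\Big|\le\frac\theta{50}.
\end{equation}

The polygon $\Gamma$ follows the boundary of the unit square in the plane $z=0$, except over the gadget intervals on the side $y=0$. Over the interval of $g$ it makes $N$ \emph{passes} from left to right. Pass $a$ follows the graph $z=\lambda\varphi_{g,a}(x)$ in the plane $y=0$. Between consecutive passes it makes a \emph{return} from right to left along $z=0$.

\paragraph{Step 3: The least spanning area.}
The next lemma says that a nearly optimal disk has to make a selection.

\begin{lemma}\label{lem:select}
If $1/\lambda$ exceeds a suitable moderate bound, then $A(\Gamma)$ is within $\lambda^2\theta/100$ of the minimum, over all selections, of
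\begin{equation}\label{eq:value}
1+\lambda\sum_g\sum_{a\ne a_g}\|\varphi_{g,a}\|_1+\frac{\lambda^2}2E(f).
\end{equation}
\end{lemma}

\begin{proof}
Given a selection, pair each pass $a<a_g$ with the return after it, and each pass $a>a_g$ with the return before it. Each pair bounds a vertical wall of area $\lambda\|\varphi_{g,a}\|_1$. The rest of $\Gamma$ bounds the graph of $\lambda\tilde f$, whose area is at most $1+\lambda^2E(f)/2$. Lipschitz functions with the same boundary values approximate $\tilde f$ in energy, so $A(\Gamma)$ is at most~\eqref{eq:value}.

For the lower bound, take a piecewise linear disk $D$ of area at most $A(\Gamma)+\lambda^3$. Clamping coordinates does not increase area, so we may assume that $D$ lies in $[0,1]^2\times\R$. Slice $D$ by the coordinate $x$, considering only regular values.

\emph{Every gadget commits to one option.} Each slice has one \emph{main arc}, which starts on the side $y=1$ and has length at least $1$. Over a gadget, the points to be matched alternate between passes and returns. Since the matching is non-crossing, the main arc ends on a pass $a(x)$, and every other arc joins a pass to a return. Hence
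\[
\area(D)\ge1+\lambda\sum_{g,a}\|\varphi_{g,a}\|_1-\lambda\sum_gS_g,\qquad\text{where }S_g=\int|\varphi_{g,a(x)}(x)|\,dx .
\]
Main arcs of different slices are disjoint, so $a(x)$ is nondecreasing within each gadget.

Say that a guard of option $a$ is \emph{used} if $a(x)=a$ somewhere on its support. The guards move left as $a$ grows, so a gadget uses at most one left guard and at most one right guard. If it uses both, with options $a^-$ and $a^+$, then $a^-\le a^+$. Call the gadget \emph{committed} if $a^-=a^+$, and denote this option by $a_g$. In that case $a(x)=a_g$ between the two guards, and $S_g\le\|\varphi_{g,a_g}\|_1\le\rho\Lambda+O^*(\lambda)$.

The right guard of option $a$ has norm at most $\rho U(N+1-a)+O^*(\lambda)$. So in an uncommitted gadget the guards contribute at most $\rho UN+O^*(\lambda)$ to $S_g$, and
\[
S_g\le\rho(UN+4N)+O^*(\lambda)=\rho(\Lambda-2)+O^*(\lambda).
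\]
Then $\area(D)$ would exceed~\eqref{eq:value} by at least $2\lambda\rho-O^*(\lambda^2)$, which is impossible for small $\lambda$. Thus all gadgets are committed, and we obtain a selection $(a_g)$.

\emph{Cutting off the other passes.} In each gadget, choose $x^-$ just to the right of the left guard of $a_g$, and $x^+$ just to the left of its right guard, in the gaps where all passes have height zero. These gaps have width $\Omega(\rho/N)$, and $\area(D)\le1+O^*(\lambda)$. So we can choose $x^\pm$ such that the arcs other than the main arc have total length $O^*(\lambda)$. Each of these arcs maps to a closed loop in a plane $x=x^\pm$.

Cut $D$ along the arcs at $x^-$ whose ends precede pass $a_g$, and along the arcs at $x^+$ whose ends follow it. Let $D_0$ be the part containing the side $y=1$. The earlier passes are flat to the left of $x^-$, and the later ones are flat to the right of $x^+$. So $\partial D_0$ retains only flat portions of the unselected passes, and these cancel against the retained portions of the returns. As a $1$-chain, $\partial D_0$ is therefore the boundary of the graph of $\lambda\tilde f$ plus some of the small loops.

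A slice arc that starts on a non-flat portion of an unselected pass stays outside $D_0$, so it ends on a return. The parts cut off thus have area at least $\lambda\sum_g\sum_{a\ne a_g}\|\varphi_{g,a}\|_1$.

\emph{The main sheet.} We bound $\area(D_0)$ by a calibration argument~\cite{HL}. Since $|\hat f_j|=O^*(j^{-2})$, some partial sum $\psi$ of the series~\eqref{eq:series}, with a moderate number of terms, has $\int|\nabla\psi|^2\ge E(f)-\theta/100$. It is harmonic, its gradient is moderate, and $\int\nabla\psi\cdot\nabla\tilde f=\int|\nabla\psi|^2$. The vector field
\[
V=\Big(-\lambda\psi_x,\;-\lambda\psi_y,\;\sqrt{1-\lambda^2|\nabla\psi|^2}\Big)
\]
on $[0,1]^2\times\R$ has unit length and zero divergence. Its flux through a surface depends only on the boundary of the surface, and is at most its area. The flux through the graph of $\lambda\tilde f$ is
\[
\int\Big(\lambda^2\nabla\psi\cdot\nabla\tilde f+\sqrt{1-\lambda^2|\nabla\psi|^2}\Big)\ge1+\frac{\lambda^2}2\int|\nabla\psi|^2-O^*(\lambda^4).
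\]
The small loops bound disks of total area $O^*(\lambda^2)$ in the planes $x=x^\pm$, where the normal component of $V$ is $O^*(\lambda)$. Therefore
\[
\area(D_0)\ge1+\frac{\lambda^2}2E(f)-\frac{\lambda^2\theta}{200}-O^*(\lambda^3).
\]
Adding the parts cut off completes the proof.
\end{proof}

\paragraph{Step 4: Completing the reduction.}
Fix a rational $\lambda$ with moderate reciprocal, small enough that~\eqref{eq:energy} and Lemma~\ref{lem:select} hold and $A(\Gamma)\le3/2$. Define the rational number
\[
A_0=1+\lambda\sum_{g,a}\|\varphi_{g,a}\|_1-\lambda\rho\Lambda L/2 .
\]
By~\eqref{eq:norm}, \eqref{eq:energy} and Lemma~\ref{lem:select}, $A(\Gamma)$ is within $0.03\,\lambda^2\theta$ of $A_0+\lambda^2\theta\,\Phi_{\min}/(2\pi)$.

Move the vertices one at a time to nearby points of a fine grid so that no four are coplanar. This makes $\Gamma$ simple, and can be done while changing $A(\Gamma)$ by at most $0.01\,\lambda^2\theta$. Now
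\[
A(\Gamma)\le A_0+0.04\,\lambda^2\theta\ \text{ if there is a $k$-clique},\qquad
A(\Gamma)\ge A_0+0.11\,\lambda^2\theta\ \text{ otherwise}.
\]
Moderate numbers have polynomially many bits, so the construction takes polynomial time. Approximating $A(\Gamma)$ with relative error $\eps=\lambda^2\theta/100$ separates the two cases, and $1/\eps$ is moderate. A scheme polynomial in $1/\eps$ would thus decide \textsc{Clique} in time $N^{O(1)}2^{k^{O(1)}}$. This proves our second main result.

\begin{theorem}\label{thm:hard}
Given a simple polygon $\Gamma$ in $\R^3$ with rational vertices and a rational number $t$, it is NP-hard to decide whether $A(\Gamma)\le t$. Unless $\mathrm{FPT}=\mathrm{W[1]}$, no algorithm approximates $A(\Gamma)$ within a factor $1+\eps$ in time polynomial in the input size and $1/\eps$. The same holds for the homotopy area of two simple polygonal paths in $\R^3$ that meet only at their common endpoints.
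\end{theorem}

\section{Conclusion}

Homotopy area, which is polynomial in the plane, becomes NP-hard in three dimensions. It can nevertheless be approximated to any fixed relative accuracy in polynomial time, in every fixed dimension. The cost of accuracy is quasi-polynomial in $1/\eps$ and, under a standard assumption, cannot be polynomial.

Our algorithm enumerates templates and is not practical as it stands, and we do not know the best exponent in place of the $3$ in $\log^3(1/\eps)$. We also give no upper bound for the exact decision problem. Two other natural directions are free homotopies between closed curves, where the disk becomes an annulus, and curves in Riemannian manifolds.

\begin{thebibliography}{99}\small

\bibitem{AHT} I.~Agol, J.~Hass, and W.~Thurston. The computational complexity of knot genus and spanning area. \emph{Trans. Amer. Math. Soc.}, 358:3821--3850, 2006.

\bibitem{Arora} S.~Arora. Polynomial time approximation schemes for Euclidean traveling salesman and other geometric problems. \emph{J. ACM}, 45:753--782, 1998.

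\bibitem{BDE} G.~Barequet, M.~Dickerson, and D.~Eppstein. On triangulating three-dimensional polygons. \emph{Comput. Geom.}, 10:155--170, 1998.

\bibitem{BS} G.~Barequet and M.~Sharir. Filling gaps in the boundary of a polyhedron. \emph{Comput. Aided Geom. Design}, 12:207--229, 1995.

\bibitem{Bishop} C.~J. Bishop. Tree-like decompositions of simply connected domains. \emph{Rev. Mat. Iberoam.}, 28:179--200, 2012.

\bibitem{BKKV} L.~Buchbinder, Y.~Kou, B.~Krishnamoorthy, and K.~R. Vixie. Existence of minimal homotopies for immersed planar curves. arXiv:2605.29474, 2026.

\bibitem{CVJ} E.~W. Chambers and M.~Vejdemo-Johansson. Computing minimum area homologies. \emph{Comput. Graph. Forum}, 34, 2015.

\bibitem{CW} E.~W. Chambers and Y.~Wang. Measuring similarity between curves on 2-manifolds via homotopy area. arXiv:1303.7427, 2013; \emph{J. Comput. Geom.}, 10:96--126, 2019.

\bibitem{CFMMW} H.-C. Chang, B.~T. Fasy, B.~McCoy, D.~L. Millman, and C.~Wenk. From curves to words and back again: geometric computation of minimum-area homotopy. In \emph{Proc. WADS}, pages 605--619, 2023.

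\bibitem{Courant} R.~Courant. \emph{Dirichlet's Principle, Conformal Mapping, and Minimal Surfaces}. Interscience, 1950.

\bibitem{Douglas} J.~Douglas. Solution of the problem of Plateau. \emph{Trans. Amer. Math. Soc.}, 33:263--321, 1931.

\bibitem{DF} R.~G. Downey and M.~R. Fellows. Fixed-parameter tractability and completeness II: on completeness for W[1]. \emph{Theoret. Comput. Sci.}, 141:109--131, 1995.

\bibitem{DunH} N.~M. Dunfield and A.~N. Hirani. The least spanning area of a knot and the optimal bounding chain problem. In \emph{Proc. 27th Sympos. on Computational Geometry}, 2011.

\bibitem{DH} G.~Dziuk and J.~E. Hutchinson. The discrete Plateau problem: algorithm and numerics. \emph{Math. Comp.}, 68:1--23, 1999.

\bibitem{FKW} B.~T. Fasy, S.~Karako\c{c}, and C.~Wenk. On minimum area homotopies of normal curves in the plane. arXiv:1707.02251, 2017.

\bibitem{FHRV} M.~R. Fellows, D.~Hermelin, F.~Rosamond, and S.~Vialette. On the parameterized complexity of multiple-interval graph problems. \emph{Theoret. Comput. Sci.}, 410:53--61, 2009.

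\bibitem{HL} R.~Harvey and H.~B. Lawson. Calibrated geometries. \emph{Acta Math.}, 148:47--157, 1982.

\bibitem{Klincsek} G.~T. Klincsek. Minimal triangulations of polygonal domains. \emph{Ann. Discrete Math.}, 9:121--123, 1980.

\bibitem{Knuth} D.~E. Knuth. A generalization of Dijkstra's algorithm. \emph{Inform. Process. Lett.}, 6:1--5, 1977.

\bibitem{KT} A.~N. Kolmogorov and V.~M. Tikhomirov. $\eps$-entropy and $\eps$-capacity of sets in function spaces. \emph{Uspekhi Mat. Nauk}, 14(2):3--86, 1959.

\bibitem{Nie} Z.~Nie. On the minimum area of null homotopies of curves traced twice. Preprint, 2014.

\bibitem{PP} U.~Pinkall and K.~Polthier. Computing discrete minimal surfaces and their conjugates. \emph{Experiment. Math.}, 2:15--36, 1993.

\bibitem{Rado} T.~Rad\'o. On Plateau's problem. \emph{Ann. of Math.}, 31:457--469, 1930.

\bibitem{Sullivan} J.~M. Sullivan. \emph{A Crystalline Approximation Theorem for Hypersurfaces}. PhD thesis, Princeton University, 1990.

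\bibitem{Tsuchiya} T.~Tsuchiya. Discrete solution of the Plateau problem and its convergence. \emph{Math. Comp.}, 49:157--165, 1987.

\end{thebibliography}

\appendix

\section{Proof for Observation~\ref{obs:gap}}\label{app:gap}

While three consecutive vertices are collinear, cut off their triangle, which has area zero. This does not change $A(\Gamma)$. If fewer than three vertices remain, we have a triangulation of area zero.

Otherwise, choose a linear map to the plane that keeps every two consecutive edges linearly independent. This asks that $n$ nonzero quadratic polynomials in its entries not vanish, so the entries can be integers of size $O(n)$. The image of the polygon is a closed walk without backtracking in its own arrangement, so it is not contractible in that graph.

If the image of a spanning disk missed a point in every bounded cell, we could retract it onto the graph. Hence it covers some bounded cell. Such a cell has area at least $2^{-O(b+\log n)}$, and the linear map expands areas by a factor $O(n^2)$.\qed

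\section{Proof for Lemma~\ref{lem:long}}\label{app:long}

\paragraph{Slabs.}
Delete edges of length zero. Choose a rational linear function $\tau$ of norm at most $1$ that changes by at least $|e|/\kappa$ along every edge $e$, where $\kappa=O(n)$. A random unit vector has this property with room to spare and with constant probability, so a search of a grid of $n^{O(1)}$ vectors finds one. Let $e(t)$ be the point of the line through $e$ at which $\tau=t$. Its velocity $e'$ satisfies $1\le|e'|\le\kappa$. For two edges, put $w_{ef}(t)=e(t)-f(t)$.

Let $\eta=\eps/\kappa$. We mark the following values in the range of $\tau$ on $\Gamma$: the values at the vertices and, for each pair of non-parallel edges, the values $t_0$ and $t_0\pm(1+\eta)^j$ for $j\ge0$, where $t_0$ minimizes $|w_{ef}|$. The number $K$ of marked values is polynomial. A \emph{slab} is an interval between consecutive marked values. Since $|w_{ef}(t)|\ge|w_{ef}'|\,|t-t_0|$, any $t,t'$ in a slab of length greater than $1$ satisfy
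\begin{equation}\label{eq:slab}
|w_{ef}(t)-w_{ef}(t')|\le\eta\,|w_{ef}(t)|.
\end{equation}

Set $R=n^2K/\eta$ and $\delta=\eps^3/(n^2K^2R\kappa)$. The \emph{samples} are the vertices of $\Gamma$, together with the points of $\Gamma$ at which $\tau$ is a multiple of $\delta/\kappa$ within $2R$ of a marked value. There are $O(nKR\kappa/\delta)$ samples. To form $\Gamma^+$, subdivide $\Gamma$ at the samples. Then, for each ordered pair of samples $p,p'$ with $0<|p-p'|\le1$, insert at $p$ an excursion to $p'$ and back, with $\lceil|p-p'|/\delta\rceil$ equal edges in each direction. We ignore the excursions until the end of the proof.

\paragraph{Cutting.}
Take a piecewise linear disk of area at most $A(\Gamma)+\eps\le2$. In every slab longer than $3R$, choose a regular level within $R$ of each end whose slice has length $O(1/R)$. Cut the disk along the arcs of these slices. There are at most $nK$ such arcs.

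Round the two levels toward the middle of the slab, to multiples $t_1<t_2$ of $\delta/\kappa$. Slide the ends of each arc along $\Gamma$ to the rounded level, and replace the arc by a segment. We call these segments \emph{cuts}. They are non-crossing diagonals of length $O(1/R)$ between samples, and no two share an endpoint. Each replacement costs $O(1/R^2)$ by the coning bound. So the values of $A$ over the resulting polygons sum to at most $A(\Gamma)+O(\eps)$.

Call the part of an edge between $t_1$ and $t_2$ a \emph{middle segment}. Along a slice arc, $\tau$ is larger on one side and smaller on the other. So if a polygon continues along a middle segment at one end of a cut, it does so at the other end as well. There are therefore two kinds of polygons. A \emph{tube} alternates between cuts and middle segments of one slab. An \emph{outer} polygon contains no middle segment, and all its edges other than cuts have length at most $\delta$. Each cut separates a tube from an outer polygon.

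\paragraph{Tubes.}
Consider a tube, and let $\ell=t_2-t_1\ge1$. Consecutive middle segments are joined by a cut. So by~\eqref{eq:slab}, any two of its middle segments $e,f$ satisfy $|w_{ef}|=O(n/R)=O(\eta)$ throughout the slab, and $|e'-f'|=O(\eta)$. Let $v$ be the velocity of one of them and $\Pi$ the orthogonal projection along $v$. Put $D_{ef}=|\Pi w_{ef}(t_1)|$. From $\tau(w_{ef})=0$ and $\tau(v)=1$ we get $|w_{ef}|\le(1+\kappa)|\Pi w_{ef}|$. With~\eqref{eq:slab}, this gives
\begin{equation}\label{eq:width}
\eta\,|w_{ef}(t)|=O(\eps D_{ef}),\qquad|\Pi w_{ef}(t)|=(1\pm O(\eps))D_{ef}\qquad(t_1\le t\le t_2).
\end{equation}

Slice any piecewise linear disk spanning the tube by hyperplanes orthogonal to $v$. Over a range of length at least $|v|\ell-O(\eta)$, these hyperplanes miss the cuts and meet each middle segment once. If $e(t)$ and $f(t')$ lie in the same hyperplane, then $|t-t'|=O(|w_{ef}(t)|)$. As $|\Pi f'|=O(\eta)$, it follows from~\eqref{eq:width} that
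\[
|e(t)-f(t')|\ge|\Pi w_{ef}(t)|-|t-t'|\,|\Pi f'|\ge(1-O(\eps))D_{ef}.
\]
Let $\mathcal M$ be a non-crossing perfect matching of the middle segments that minimizes $\sum D_{ef}$. By the coarea formula,
\[
A(\text{tube})\ge(1-O(\eps))\,|v|\,\ell\sum_{ef\in\mathcal M}D_{ef}.
\]

Conversely, for each $ef\in\mathcal M$ take the quadrilateral $e(t_1)\,e(t_2)\,f(t_2)\,f(t_1)$. Matched segments run in opposite directions, so these quadrilaterals are bounded by non-crossing diagonals and edges of the tube. Each splits into two triangles, whose total area is
\[
\tfrac\ell2\big(|e'\wedge w_{ef}(t_2)|+|f'\wedge w_{ef}(t_1)|\big)\le(1+O(\eps))\,|v|\,\ell\,D_{ef}
\]
by~\eqref{eq:width}. The rest of the tube consists of polygons at level $t_1$ or $t_2$, of diameter $O(n/R)$, which we triangulate arbitrarily. Over all tubes these add $O(nK\cdot n^2/R^2)=O(\eps)$. So triangulating all tubes increases the total by $O(\eps)$.

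\paragraph{Outer polygons.}
It remains to make the outer polygons fine. Suppose that one of them traverses a cut of positive length from $p$ to $p'$. In $\Gamma^+$, let it instead follow the outward half of the excursion from $p$ to $p'$, and then the diagonal of length zero from the tip of the excursion to the sample $p'$. The inward half, the cut and this diagonal bound a collinear polygon, which we triangulate with area zero. All unused excursions are also cut off by triangles of area zero.

The outer polygons are now fine and have the same values of $A$ as before. Each has $O(nK)$ corners, and together they have $O(nKR\kappa/\delta)$ vertices. Hence $\sum_in_iM_i\delta^2=O(n^2K^2R\kappa\delta)=O(\eps^3)$.\qed

\section{Proof for Lemma~\ref{lem:coupling}}\label{app:coupling}

We construct the $\mu_l$ in order, each with at most $2L$ nonzero entries. Let $Y$ be the union of the supports of $\mu_1,\dots,\mu_{l-1}$, so that $|Y|\le2L^2$.

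A nontrivial linear combination of the functions $1/(x-y)^2$, for $y\in Y$, is a nonzero rational function with fewer than $2|Y|\le q$ zeros. So the matrix $(1/(x-y)^2)_{x\in X_l,\,y\in Y}$ has rank $|Y|$. Its entries are rationals of $O(\log L)$ bits. By Cramer's rule, every function $Y\to[-2,2]$ has the form $y\mapsto-\sum_x\mu^1(x)/(x-y)^2$ for some weights $\mu^1$ on $X_l$ with $\|\mu^1\|_1\le1/(4\theta)$. Here $\theta=2^{-L^{O(1)}}$ is explicit and does not depend on the earlier weights.

Apply this to the function that equals $J_{ll'}\operatorname{sign}(\mu_{l'}(y))/\|\mu_{l'}\|_1$ on the support of $\mu_{l'}$. It shows that the $l-1$ equations
\[
\langle\mu^1,\mu_{l'}\rangle=J_{ll'}\qquad(l'<l)
\]
have a solution of norm at most $1/(4\theta)$. By linear programming, find a basic solution $\mu^1$ of least $\ell_1$ norm. It has fewer than $L$ nonzero entries. By Gaussian elimination, find a solution $\mu^0$ of the homogeneous equations that is supported on at most $l$ points and has $\|\mu^0\|_1=1$.

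The vector $\mu^0+\theta\mu^1$ has norm between $3/4$ and $5/4$, has at most $2L$ nonzero entries, and has exactly the required interactions. Obtain $\mu_l$ by rounding its nonzero entries to multiples of a power of two between $\zeta/(16L)$ and $\zeta/(8L)$. This changes the vector by at most $\zeta/4$ in norm, and each interaction by at most $\zeta/2$. The rounding also keeps the bit lengths from growing with $l$, so the total time is polynomial.\qed

\end{document}
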